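# Nearly n log n time lower bounds in small space: longest common substring, element distinctness, and Boolean branching programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For longest common substring (LCS), for element distinctness, and for explicit Boolean functions, the best known lower bound on general branching programs with time $T$ and space $S$ has been $T=\Omega\big(n\sqrt{\log(n/S)/\log\log(n/S)}\big)$. It goes back to Beame, Saks, Sun and Vee (2003). We remove the square root for element distinctness and LCS, and we extend the LCS bound to instances whose common substring is long. We also prove $T=\Omega(n\log(n/S))$ for an explicit Boolean function. Finally, LCS of binary strings needs time $\Omega(n\log n/(\log\log n)^2)$ in space $n^{1-\delta}$.

## 1. Introduction

The LCS problem asks for the length $L$ of a longest common substring of two read-only strings. With $s$ words of working space, Kociumaka, Starikovskaya and Vildhøj [KSV] solve it in time $O(n^2/s)$. Ben-Nun, Golan, Kociumaka and Kraus [BGKK] achieve $\tilde O(n^2/(Ls)+n)$. The main question left open in [KSV] is how much time is necessary.

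**Model.** A *branching program* is a directed acyclic graph whose inner nodes each read one input symbol and branch on its value. Sinks carry outputs. The program has *time* $T$ if all paths have length at most $T$, and *space* $S\ge1$ if it has at most $2^S$ nodes. A randomized program is a distribution over such programs.

A RAM that makes at most $T$ reads and uses $S$ bits of memory gives a program with time $T$ and space $S+O(\log T)$. So our bounds hold for RAMs with any instruction set, even with a random oracle. Logarithms are binary.

### Best previous results

Building on Beame, Jayram and Saks [BJS] and Ajtai [A02, A05], Beame, Saks, Sun and Vee [BSSV] proved

$$T=\Omega\Big(n\sqrt{\log(n/S)/\log\log(n/S)}\Big)\tag{1}$$

for element distinctness over $[n^2]$ and for an explicit Boolean function. To our knowledge, neither bound has been improved. The first is still cited as the state of the art in [MZ].

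In [KSV], bound (1) was transferred to deterministic LCS algorithms over large alphabets, using the problem of deciding whether $L=0$. The authors remark that "it seems really difficult to substantially improve our lower bound". We know of no earlier superlinear bound parameterized by $L$, and none for binary strings.

Bounds of order $n\log(n/S)$ or more were known for other functions over large domains [BJS, BSSV, BV], and for oblivious programs [BNS]. Li and Zhong [LZ] recently obtained a logarithmic overhead for local decision trees. In that model, each batch of positions is fixed before any of them is read.

### New results

The string problems and element distinctness ask whether some match exists. We say a program *accepts* when it reports that there is none. It has *miss probability* $\varepsilon$ if it accepts

- every input without a match with probability at least $1/2$, and
- every input with a match with probability at most $\varepsilon$.

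This covers two-sided error $\varepsilon\le1/2$. Deterministic algorithms have $\varepsilon=0$. So do Las Vegas algorithms, if we stop and reject at twice the expected time.

Put $\Lambda(M)=\log M/\log\log M$. Theorems 1–3 apply whenever the argument of $\Lambda$ or $\log$ exceeds an absolute constant.

**Theorem 1.** Deciding whether $n$ elements of $[n^2]$ are distinct, with miss probability $\varepsilon$, requires
$$T=\Omega\big(n\,\Lambda(\min\{n/S,\ 1/\varepsilon\})\big).$$
The same holds for deciding whether two strings of total length $n$ over $[n^2]$ share a letter.

**Theorem 2.** Let $\ell\ge1$. Consider two strings of length $n$ over an alphabet of size $n^2$. Distinguishing $2\ell\le L\le3\ell$ (no match) from $4\ell<L\le5\ell+1$ (match), with miss probability $\varepsilon$, requires
$$T=\Omega\big(n\,\Lambda(\min\{n/(\ell S),\ 1/\varepsilon\})\big).$$

**Theorem 3.** There is a polynomial-time computable $f:\{0,1\}^n\to\{0,1\}$ such that every randomized branching program computing $f$ with error $1/3$ has
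$$T=\Omega(n\log(n/S)).$$

**Theorem 4.** Fix $0<\delta<1$. Every deterministic or Las Vegas program that computes the LCS length of two binary strings of length $n$ in space $S\le n^{1-\delta}$ has
$$T=\Omega_\delta\big(n\log n/(\log\log n)^2\big).$$

Theorem 2 determines, up to a factor $O(\log n)$, the space needed to solve LCS in linear time as a function of $L$ (Corollary 6). Theorem 4 shows that LCS itself exceeds the previous record for Boolean functions.

We do not prove the near-quadratic time-space product suggested in [KSV]. Theorems 1 and 2 are superlinear only when $\varepsilon\to0$. They have full strength for algorithms that succeed with high probability.

### Method

As in [BRS, BJS, A02, BSSV], we split a computation of length $kn$ between two decision trees. The difficulty is adaptivity: the positions one tree leaves unread depend on the values the other leaves unread. The argument of [BSSV] loses a factor $k^{O(k^2)}$ to control this dependence. We handle it in two new ways.

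1. We split time unevenly, as in [A02, BSSV], and then *subsample* the larger unread set so that the two sets have size ratio $k^2$. Each side of a rectangle then pays only for specifying the other side's positions. The loss drops to $k^{O(k)}$.
2. For Boolean inputs, we flip four sparse random sets of positions. The condition that they are unread factors into a four-party cylinder intersection, to which the method of [BNS] applies. The loss drops to $2^{O(k)}$.

## 2. Stages and traces

Throughout, $k$ is an integer that is at least a sufficiently large absolute constant $k_0$.

An *$(r,S)$-program* has at most $2^S$ states and runs in $r$ stages from a fixed initial state. Each stage runs a decision tree determined by the stage number and the current state. The leaf reached gives the next state, and the final state determines the output. The *height* is the largest depth of these trees. A branching program with time $T$ and space $S$ is an $(r,S)$-program of height $\lceil T/r\rceil$, with one tree per node.

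The *trace* of an input is its sequence of states $\tau=(\tau_0,\dots,\tau_r)$. There are at most $2^{rS}$ traces.

Fix $J\subseteq[r]$ and a trace $\tau$. *Bob* is the decision tree that runs each stage $t\in J$ from $\tau_{t-1}$ and checks that it ends in $\tau_t$. *Alice* does the same for the stages outside $J$. Both trees are defined on all inputs. We use two facts.

**(F1)** An input has trace $\tau$ if and only if it passes both Alice's and Bob's checks.

**(F2)** Changing positions that a decision tree does not read on $x$ does not change the leaf it reaches. In particular, it does not change the set of positions read.

## 3. Element distinctness

Let $R=4m^2$ and $x\in[R]^{2m}$. Call the first $m$ positions *left* and the others *right*. Let $N(x)$ count the pairs consisting of a left and a right position with equal letters. For uniform $x$, we have $\mathbb E N=1/4$.

**Lemma 5.** Suppose a randomized $(k^5,S)$-program of height at most $m/k^4$ accepts a uniform input with probability at least $1/8$. Suppose it accepts each input with $N(x)>0$ with probability at most $\varepsilon$. Then $\min\{m/S,1/\varepsilon\}\le k^{40k}$.

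*Proof.* Put $r=k^5$ and $\gamma=k^{-10k}$. We assume $S\le\gamma^2m$ and prove $\varepsilon\ge\gamma^4$. It suffices to show that every deterministic program with these parameters that accepts at least $1/16$ of the inputs satisfies

$$\mathbb E\big[N(x)\,\mathbf 1[x\text{ is accepted}]\big]\ge\gamma^3.\tag{2}$$

Indeed, the coins select such a program with probability at least $1/16$, so (2) gives $\varepsilon/4\ge\gamma^3/16$.

Set
$$v=\lceil\gamma m\rceil,\qquad u=k^2v,\qquad b=\lfloor2m/k^3\rfloor.$$
Then $v\ge1/\gamma$ and $u,b\le m/4$.

*Step 1: choosing Bob's stages.* Each input causes at most $km$ reads. So at least $m/2$ right positions are read in at most $2k$ stages each. There are at most $r^{2k}/2=1/(2\gamma)$ sets $J\subseteq[r]$ of size $2k$. Hence each input has such a set $J$ for which at least $v$ right positions are read in no stage outside $J$.

Fix a $J$ that works for as many accepted inputs as possible. Let $G$ be the set of all accepted inputs for which it works. Then $|G|\ge(\gamma/8)R^{2m}$, and Bob reads at most $b$ positions.

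For $x\in G$, use the two trees of its trace to define:

- $V(x)$, the first $v$ right positions that Alice does not read;
- $W(x)$, the first $m-b$ left positions that Bob does not read.

Let
$$\Gamma=\{(x,U):x\in G,\ U\subseteq W(x),\ |U|=u\}.$$
Every $x\in G$ occurs in exactly $\binom{m-b}{u}$ pairs. Also,
$$\binom mu\Big/\binom{m-b}{u}\le(1+2b/m)^u\le e^{4v/k}.$$
Since $rS\le r\gamma v$ and $v\ge1/\gamma$, for large $k$ we obtain

$$2^{rS}\binom muR^{2m}\le2^{v/64}\,|\Gamma|.\tag{3}$$

*Step 2: rectangles.* Partition $\Gamma$ into classes according to the trace, the set $U$, the set $V=V(x)$, and the letters outside $U\cup V$.

Let $(x,U)$ and $(y,U)$ lie in one class. Let $z$ agree with $y$ on $V$ and with $x$ elsewhere. By (F2), Alice reaches the same leaf on $z$ as on $x$, and Bob reaches the same leaf on $z$ as on $y$. So $z$ has the same trace by (F1), and $V(z)=V$ and $W(z)=W(y)\supseteq U$. Thus $(z,U)$ lies in the same class.

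Each class is therefore a product $P\times Q$ with $P\subseteq[R]^U$ and $Q\subseteq[R]^V$.

*Step 3: usually $P$ is dense.* There are at most $2^{rS}\binom mu\binom mvR^{2m-u-v}$ classes, and $\binom mv\le(e/\gamma)^v$. By (3), the classes with $|P|<2^{-u/32}R^u$ contain at most
$$2^{v/64}(e/\gamma)^v\,2^{-k^2v/32}\,|\Gamma|\le|\Gamma|/4$$
pairs in total, because $\log(1/\gamma)=10k\log k$.

*Step 4: usually $Q$ is dense.* Here we avoid paying for the choice of $V$. Fix a trace $\tau$ and a set $U$. Alice's tree for $\tau$ defines $V(x)$ on every input where she leaves at least $v$ right positions unread.

For each such $x$, consider the subcube obtained by varying the letters in $V(x)$. By (F2), $V(\cdot)$ is constant on this subcube. So any two of these subcubes are equal or disjoint, and there are at most $R^{2m-v}$ of them.

Within one subcube, the inputs $x$ with trace $\tau$ and $(x,U)\in\Gamma$ all lie in one class $P\times Q$. There are at most $|Q|$ of them. Summing over $\tau$, $U$ and the subcubes, the classes with $|Q|<2^{-v/32}R^v$ contain at most
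$$2^{rS}\binom muR^{2m}\,2^{-v/32}\le2^{-v/64}|\Gamma|\le|\Gamma|/4$$
pairs.

*Step 5: collisions.* At least half of $\Gamma$ lies in classes not excluded by Steps 3 and 4. Fix such a class. Let $p$ be the distribution of a random coordinate of a random element of $P$, and define $q$ likewise from $Q$.

By subadditivity and concavity of entropy, both $p$ and $q$ have entropy at least $\log R-1/32$. By Pinsker's inequality, each is within total variation distance $1/8$ of uniform. So each gives probability less than $1/(2R)$ to at most $R/4$ letters. Therefore $\sum_ap(a)q(a)\ge1/(8R)$.

The average of $N$ over the class is thus at least $uv/(8R)$. The left side of (2) is at least
$$\frac\gamma8\cdot\frac12\cdot\frac{uv}{8R}\ge\frac{k^2\gamma^3}{512}\ge\gamma^3.\qquad\blacksquare$$

**Proof of Theorem 1.** Let $m=\lfloor n/2\rfloor$. If $n$ is odd, fix the last letter to $n^2>R$. A uniform $x\in[R]^{2m}$ has distinct letters with probability at least $1/2$. So a program for either problem meets the two acceptance conditions of Lemma 5.

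Let $k=\max\{k_0,\lceil2T/m\rceil\}$. If $m\ge2k^4$, then $\lceil T/k^5\rceil\le m/k^4$, and the lemma gives $\min\{m/S,1/\varepsilon\}\le k^{40k}$. If $m<2k^4$, this inequality is trivial. Solving for $k$ proves the theorem. ∎

## 4. Long common substrings

We hide each letter in a run of zeros, so that finding it costs about $\ell$ reads. The union bound over starting nodes is in the style of Borodin and Cook [BC].

**Proof of Theorem 2.** Let $m=\lfloor n/(5\ell+2)\rfloor$ and $x\in[R]^{2m}$. Choose independent uniform offsets $p_i\in[\ell]$. Encode $x_i$ by the *slot*
$$0^{2\ell+p_i}\;x_i\;0^{3\ell-p_i}\;\#.$$
The left slots form the first string and the right slots form the second. The two strings use different separators $\#$, and each is padded to length $n$ with its own separator.

If $N(x)=0$, then $2\ell\le L\le3\ell$. Otherwise $4\ell<L\le5\ell+1$.

Fix $x$ and a decision tree of depth $q$. Say the tree *hits* slot $i$ if it reads the cell containing $x_i$. We claim

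$$\Pr_p[\text{at least }h\text{ slots are hit}]\le\binom qh\ell^{-h}.\tag{4}$$

To see this, specify the first $h$ times at which a new slot is hit. A read at a specified time returns that slot's letter and fixes its offset. Any other read up to the last specified time either lies in a slot already hit, or returns a zero or a known separator. So the specified times determine the computation up to that point. They force the offsets of $h$ particular slots, an event of probability $\ell^{-h}$. This proves (4).

Now put
$$k=\max\{k_0,\lceil12T/(m\ell)\rceil\},\qquad q=\lceil T/k^5\rceil,\qquad h=\lceil m/k^4\rceil.$$
It suffices to show $\min\{m/(S+1),1/\varepsilon\}\le k^{40k}$. We may assume $m/(S+1)>k^{40k}$. Then $h\ge2eq/\ell$ and $h\ge S+3$.

Treat the offsets as coins, and simulate the LCS program on $x$ in $k^5$ stages of $q$ steps. A stage reads $x_i$ only when it first hits slot $i$. If a stage is about to hit an $h$-th slot, enter a permanent rejecting state. This gives a randomized $(k^5,S+1)$-program of height at most $m/k^4$.

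By (4) and a union bound over starting nodes, the simulation is cut off with probability at most $2^{S-h}\le1/8$. It therefore accepts a uniform input with probability at least $\frac34\cdot\frac12-\frac18$. It accepts each input with $N(x)>0$ with probability at most $\varepsilon$. Lemma 5 finishes the proof. ∎

**Corollary 6.** Let $\log n\le\ell\le n/\log^2n$. To solve LCS with high probability in time $O(n)$ on instances with $L\ge\ell$, $\Omega(n/\ell)$ bits of space are necessary and $O((n/\ell)\log n)$ bits suffice.

*Proof.* Necessity follows from Theorem 2.

Sufficiency combines known results. The randomized algorithm of [BGKK, Sections 3–4] selects $O(n/\ell)$ anchors in time $O(n+\ell\log^2n)$. It then builds a sparse suffix tree on $O(n/\ell)$ suffixes, and finishes in time $O((n/\ell)\log n)$. It uses $O(n/\ell+\log n)$ words. Build the tree with the Monte Carlo algorithm of Gawrychowski and Kociumaka [GK], which takes $O(n)$ time and $O(n/\ell)$ words. ∎

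## 5. An explicit Boolean function

We use two known facts.

**Small-bias lists** [NN, ABNNR]. There is a constant $c$ with the following property. For $\eta\le1/2$ and $q=\lfloor\eta^cm\rfloor\ge1$, one can construct in time $\mathrm{poly}(m)$ elements $\alpha_1,\dots,\alpha_m\in\mathbb F_{2^q}$ such that
$$\big|\mathbb E_i(-1)^{\mathrm{Tr}(\beta\alpha_i)}\big|\le\eta\qquad\text{for all }\beta\ne0.$$
Here $\mathrm{Tr}$ is the field trace to $\mathbb F_2$, and the field is constructed by [Sh]. The cited constructions give length $q/\eta^{O(1)}$. To get length exactly $m$, repeat a list of bias $\eta/2$ cyclically.

**The Cauchy–Schwarz bound** [BNS]. Let $h_1,\dots,h_4$ be independent, and let $\chi$ be a real function of them. Let each $\psi_s$ take values in $[-1,1]$ and not depend on $h_s$. Then

$$\big|\mathbb E[\chi\,\psi_1\psi_2\psi_3\psi_4]\big|^{16}\le\mathbb E\prod_{\omega\in\{0,1\}^4}\chi(h_1^{\omega_1},\dots,h_4^{\omega_4}),\tag{5}$$

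where $h_s^0,h_s^1$ are independent copies of $h_s$.

**The function.** Let $m=\lfloor n/5\rfloor$. The input has four blocks $x^1,\dots,x^4\in\mathbb F_2^m$, and its remaining bits encode an integer $j\ge1$ in unary. Take the list above for $\eta=2^{-j}$, and set $\Phi(y)=\sum_iy_i\alpha_i$. Define
$$f=\mathrm{Tr}\big(\Phi(x^1)\,\Phi(x^2)\,\Phi(x^3)\,\Phi(x^4)\big).$$
Set $f=0$ if $q=0$ or the encoding of $j$ is invalid.

**Proof of Theorem 3.** Let $k=\max\{k_0,\lceil T/m\rceil\}$. We show $m/S\le2^{O(k)}$, so we may assume $m\ge2^{Ck}$ for a large constant $C$. Put
$$r=8^k,\qquad\gamma=4^{-k-1},\qquad j=80(k+1),\qquad d=\lfloor q/(2j)\rfloor.$$
Then $\eta=\gamma^{40}$, $2^{-q}\le\eta^{2d}$, and $d\ge m2^{-O(k)}$.

Fix the bits encoding $j$. Fix the coins so that the program is correct on at least $2/3$ of all $x=(x^1,\dots,x^4)$. Cut it into $r$ stages of height $H\le2km/r$. Write $\chi=(-1)^f$.

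*Step 1: splitting the stages.* This is a second-moment argument as in [BJS]. Choose $J\subseteq[r]$ uniformly. Call $x$ *good* if Alice leaves at least $\gamma m$ positions unread in each of blocks 1 and 2, and Bob does so in each of blocks 3 and 4.

Fix $x$ and a block. At least $m/2$ of its positions are read in at most $2k$ stages. Let $Z$ count those among them that the relevant player leaves unread. Then $\mathbb EZ\ge4^{-k}m/2=2\gamma m$.

The indicators of two positions are independent unless some stage reads both. So $\mathrm{Var}\,Z\le2kH\,\mathbb EZ$, and Chebyshev's inequality gives
$$\Pr[Z<\gamma m]\le\frac{8kH}{\mathbb EZ}\le\frac{32k^24^k}{r}\le\frac1{40}.$$
We can therefore fix $J$ so that at least $9/10$ of the inputs are good.

*Step 2: one trace.* Fix a trace. By (F1), the indicator of the good inputs with this trace is a product $F_AF_B$ of two $0/1$ functions, determined by Alice's leaf and Bob's leaf respectively. We claim

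$$\big|\mathbb E[\chi F_AF_B]\big|\le2^{1-d}.\tag{6}$$

Let $h_s$ be a sequence of $d$ independent uniform positions of block $s$. In sums, $h_s$ stands for the sum of the corresponding unit vectors.

For $s=1,2$, let $\zeta_s(x)$ be the fraction of block $s$ that Alice leaves unread. Define
$$\phi_s(x,h_s)=\begin{cases}(\gamma/\zeta_s(x))^d&\text{if }F_A(x)=1\text{ and Alice reads no position of }h_s\text{ on }x,\\0&\text{otherwise.}\end{cases}$$
Define $\phi_3,\phi_4$ in the same way from Bob. Each $\phi_s$ lies in $[0,1]$, and its average over $h_s$ is $\gamma^dF_A(x)$ or $\gamma^dF_B(x)$. Hence

$$\gamma^{4d}\,\mathbb E[\chi F_AF_B]=\mathbb E_{x,h}\Big[\chi(x)\prod_{s=1}^4\phi_s(x,h_s)\Big].\tag{7}$$

Substitute $x=z+h_1+h_2+h_3+h_4$, where $z$ is uniform and independent of the $h_s$. The key identity is
$$\phi_1(x,h_1)\,\phi_2(x,h_2)=\phi_1(z+h_3+h_4,h_1)\,\phi_2(z+h_3+h_4,h_2).$$
If either side is nonzero, then on the corresponding input Alice reads no position of $h_1$ or $h_2$. By (F2) she reaches the same leaf on both inputs, so the two sides are equal. Likewise,
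$$\phi_3(x,h_3)\,\phi_4(x,h_4)=\phi_3(z+h_1+h_2,h_3)\,\phi_4(z+h_1+h_2,h_4).$$

For fixed $z$, the four new factors do not depend on $h_2,h_1,h_4,h_3$ respectively. Apply (5) and use the linearity of $\Phi$. The sixteenth power of the expectation in (7), conditioned on $z$, is at most
$$\mathbb E(-1)^{\mathrm{Tr}(y_1y_2y_3y_4)},\qquad y_s=\Phi(h_s^0)+\Phi(h_s^1).$$

Each $y_s$ is a sum of $2d$ independent elements of the list. So it has bias at most $\eta^{2d}$ against every nontrivial character, and $\Pr[y_s=0]\le2^{-q}+\eta^{2d}\le2\eta^{2d}$. Conditioning on $y_1,y_2,y_3$ bounds the last expectation by $7\eta^{2d}$. Thus
$$\big|\mathbb E[\chi F_AF_B]\big|\le2\gamma^{-4d}\eta^{d/8}=2\gamma^d,$$
which proves (6).

*Step 3: summing over traces.* The trace determines the output, and the output has correlation at least $1/3$ with $\chi$. So $1/3\le1/10+2^{rS}2^{1-d}$. This gives $rS\ge d-4$, and hence $m/S\le2^{O(k)}$. ∎

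## 6. Binary strings

Writing the letters of Section 4 in binary would lose a factor $\log n$. We instead use a problem whose changeable pieces have only $O(\log k)$ bits. It consists of many copies of an asymmetric membership test, in the spirit of [MNSW].

### 6.1 A lookup problem

In this section, $g=k^2$ and $\gamma=k^{-25k}$. For each $i\in[m]$ there are two variables,
$$a_i\in\{0,1\}^g\qquad\text{and}\qquad b_i=(c_i,e_i)\in[g]\times\{0,1\}.$$
An input is *clean* if $a_i[c_i]\ne e_i$ for all $i$. Clean inputs correspond bijectively to pairs $(a,c)$, so there are $(g2^g)^m$ of them.

For a run of a staged program, let $A_i$ and $B_i$ be the sets of stages that read $a_i$ and $b_i$. The run is *tame* if
$$\sum_i|A_i|\le k^3m,\qquad\sum_i|B_i|\le km,\qquad|\{i:A_i\cap B_i\ne\emptyset\}|\le\gamma m.$$

**Lemma 7.** Suppose a deterministic $(r,S)$-program accepts only clean inputs, and accepts at least $1/4$ of them with a tame run. Then $rS\ge\gamma m-\log(8m/\gamma)$.

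*Proof.* Independently put each stage in $J$ with probability $k^{-6}$, in $K$ with probability $k^{-3}$, and otherwise in neither. Bob has the stages in $J$, and Alice has all the others. Define
$$V=\{i:B_i\subseteq J,\ A_i\cap K=\emptyset\},\qquad Y=\{i\in V:A_i\cap J=\emptyset\}.$$
Alice's leaf determines $V$. She does not read $b_i$ for $i\in V$, and Bob does not read $a_i$ for $i\in Y$.

Fix a tame run. If $A_i\cap B_i=\emptyset$, then
$$\Pr[i\in V]=k^{-6|B_i|}(1-k^{-3})^{|A_i|},\qquad\Pr[i\notin Y\mid i\in V]\le2|A_i|k^{-6}.$$
If $|A_i|\le k^5$, such an index contributes at least $\frac12\Pr[i\in V]$ to $\mathbb E[2|Y|-|V|]$. Otherwise it contributes at least $-e^{-k^2}$.

At least $m/3$ indices have $A_i\cap B_i=\emptyset$, $|A_i|\le4k^3$ and $|B_i|\le4k$. Therefore
$$\mathbb E[2|Y|-|V|]\ge m\big(\tfrac16e^{-5}k^{-24k}-e^{-k^2}-\gamma\big)\ge2\gamma m.$$
Since $2|Y|-|V|\le m$, it is at least $\gamma m$ with probability at least $\gamma$. So we can fix $J$ and $K$ such that at least a $\gamma/4$ fraction of the clean inputs are accepted with $|Y|\ge\gamma m$ and $|V|\le2|Y|$.

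Fix an accepting trace and an integer $y\ge\gamma m$. Let $F$ be the set of inputs with this trace, $|Y|=y$ and $|V|\le2y$. We show that $F$ has density at most $2^{1-y}$ among the clean inputs. Summing over traces and $y$ then gives $\gamma/4\le2^{rS}m\,2^{1-\gamma m}$, which is the lemma.

Partition $F$ into classes according to $V$, $Y$, and the variables with index outside $Y$. Take two inputs in one class, and combine the $a$-variables of the first with the $b$-variables of the second. By (F1) and (F2) the result is accepted, so it is clean.

For $i\in Y$, let $C_i$ be the set of values that $c_i$ takes in the class. By the previous paragraph, $a_i[c]$ is constant on the class for each $c\in C_i$. Call the class *wide* if $\sum_{i\in Y}|C_i|\ge gy/8$, and *narrow* otherwise.

A wide class has at most $(g2^g)^y2^{-gy/8}$ members. There are at most $(e/\gamma)^{2y}$ choices of $(V,Y)$, and $(g2^g)^{m-y}$ choices of the other variables. So the wide classes have total density at most $(e/\gamma)^{2y}2^{-gy/8}\le2^{-y}$.

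A narrow class has $\prod_{i\in Y}|C_i|\le(g/8)^y$, by the AM–GM inequality. Use Alice's tree for the fixed trace to define $V$ on every clean input. By (F2), the clean inputs split into cells of size $g^{|V|}$, each obtained by varying the $b_i$ with $i\in V$.

Within a cell, choosing $Y$ and $(c_i)_{i\in V\setminus Y}$ determines the class. There are at most $4^yg^{|V|-y}$ such choices. So the narrow classes occupy at most a $4^y8^{-y}=2^{-y}$ fraction of each cell. ∎

### 6.2 Proof of Theorem 4

**Parameters.** Let $n$ be large. Let $k$ be the largest integer with $k^{100k}\le n^{\delta/3}$, so $k=\Theta_\delta(\log n/\log\log n)$. Put
$$\ell=\lceil n^{\delta/2}\rceil,\quad d=\lceil2/\delta\rceil,\quad\lambda=d\ell+\lceil\log g\rceil+3,\quad w=d+\lceil\log g\rceil+3,$$
$$m=\lfloor(n-3\lambda)/(5g\lambda)\rfloor,\qquad r=\gamma^{-2}.$$
Then $m=n^{1-\delta/2-o(1)}$ and $S\le\gamma^4m$. Suppose, for a contradiction, that

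$$T\le\frac{kmg\lambda}{32w}.\tag{8}$$

The right side is $\Theta_\delta(nk/\log k)$, so refuting (8) proves the theorem.

**Encoding.** For $(i,c,e)\in[m]\times[g]\times\{0,1\}$, define a binary *word* $\langle i,c,e\rangle$ of length $\lambda$ by concatenating:

1. a one;
2. the $d$ base-$\ell$ digits of $i-1$, each as an indicator vector of length $\ell$;
3. the pair $(c,e)$ in $\lceil\log g\rceil+1$ bits, called the *payload*;
4. a one.

Distinct triples give distinct words. The payload cells and the other ones are called *live*. A word has $w$ live cells, and their positions depend only on $i$.

Each of the strings $X_1,X_2$ starts with $0^{3\lambda}$, followed by $m$ slots of length $5g\lambda$. In each string, an independent uniform permutation assigns the *labels* $1,\dots,m$ to the slots. Each slot also has an independent uniform offset $p$. The slot with label $i$ is:

- in $X_1$, with $p\in[\lambda]$:
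$$0^p\,\langle i,1,a_i[1]\rangle\,0^{4\lambda}\,\langle i,2,a_i[2]\rangle\,0^{4\lambda}\cdots\langle i,g,a_i[g]\rangle\,0^{4\lambda-p};$$
- in $X_2$, with $p\in[g\lambda]$:
$$0^p\,\langle i,c_i,e_i\rangle\,0^{5g\lambda-\lambda-p}.$$

Pad $X_1$ with ones and $X_2$ with zeros to length $n$. The labels and offsets together form the *layout*.

The strings share a word exactly when $(a,b)$ is not clean. In that case $L\ge7\lambda$, because every word has at least $3\lambda$ zeros on each side.

Conversely, let $Z$ be a common substring of length at least $7\lambda$. Runs of zeros in $X_1$ have length at most $5\lambda$, while the words of $X_2$ are more than $5\lambda$ apart. So $Z=0^\alpha y\,0^\beta$, where $y$ begins and ends with a one, $|y|\le\lambda$, and $\alpha,\beta\le5\lambda$. It follows that $\alpha,\beta\ge\lambda$. Runs of zeros inside a word are shorter than $\lambda$, so $y$ is a whole word in both strings.

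Thus $(a,b)$ is clean if and only if $L<7\lambda$. The LCS program therefore gives a test for cleanness with miss probability $0$.

For a fixed layout and fixed coins, this test is an $(r,S)$-program on $(a,b)$. It reads $a_i$ or $b_i$ only when the LCS program reads a payload cell of the corresponding slot. By (8), each stage simulates at most $q=kmg\lambda/(16wr)$ reads.

**Runs are tame.** Fix $(a,b)$, the coins, and the starting node of a stage, and let the layout be random. Given the label of a slot in $X_s$, each of its cells is live with probability at most $\rho_s$, where
$$\rho_1=w/\lambda,\qquad\rho_2=w/(g\lambda).$$

Say a slot is *opened* at its first read of a live cell or at its $\lceil1/(2\rho_s)\rceil$-th read, whichever comes first. When a slot is opened, reveal its label and offset.

Condition on the history so far, including the revealed data. For an unopened slot $j$ and a remaining label $i$, let $\mu_j(i)$ be the fraction of offsets under which none of the cells read in slot $j$ is live. Then $1/2\le\mu_j(i)\le1$. An assignment $\pi$ of the remaining labels has conditional probability proportional to $\prod_j\mu_j(\pi(j))$. Given the labels, the offsets are uniform among the consistent ones. This has two consequences.

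- Given its label, the next read of an unopened slot in $X_s$ finds a live cell with probability at most $2\rho_s$.
- Swapping two labels changes the probability of an assignment by a factor of at most $4$. So while at least $m/2$ slots of a string are unopened, any one of them has any given label with probability at most $8/m$.

Give a read in $X_s$ weight $1$ if it is the $\lceil1/(2\rho_s)\rceil$-th read of its slot, and weight $2\rho_s$ otherwise. The weight bounds the conditional probability that the read opens a slot, even given the slot's label. The total weight in $X_s$ is at most $4\rho_sq=H_s/4$, where
$$H_1=k^3m/r,\qquad H_2=km/r.$$

We use a standard tail bound. Suppose the conditional probabilities of a sequence of events always sum to at most $\mu$. Then the number $\xi$ of events that occur satisfies $\mathbb E2^\xi\le e^\mu$, so $\Pr[\xi\ge2\mu+t]\le2^{-t}$.

Take $t=S+5$, which is at most $\gamma m/(2r)$. For each $s$, except with probability $2^{-t}$, the stage opens at most $H_s$ slots of $X_s$.

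Next count the openings whose label has already been revealed in the other string. Stop counting if either string has more than $H_1$ opened slots; note that $H_1\le m/2$. The conditional probabilities sum to at most
$$\frac{8H_1}{m}\cdot\frac{H_1+H_2}{4}\le\frac{4H_1^2}{m}.$$
So, except with probability $2^{-t}$, this count is at most $8H_1^2/m+t\le\gamma m/r$.

By a union bound, all three estimates hold for all $2^S$ starting nodes, except with probability $3/32$. A stage reads a variable only if it opens the corresponding slot. Summing the three estimates over the $r$ stages shows that the run is then tame.

**Conclusion.** Each clean input is accepted with a tame run with probability at least $1/2-3/32>1/4$. Fix the layout and coins so that this happens for at least $1/4$ of the clean inputs. The resulting program accepts only clean inputs. Lemma 7 gives
$$\gamma^2m\ge rS\ge\gamma m-\log(8m/\gamma),$$
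which is false for large $n$. This refutes (8). ∎
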